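\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathsf{I}}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\ff}{\mathbf{f}}

\begin{document}

\title[Reconstruction without semisimplicity]{Reconstruction of higher-genus
Gromov-Witten invariants without semisimplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

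\maketitle

\section{Introduction}

Two families of universal equations link the higher-genus Gromov-Witten
potentials of a projective manifold to its Frobenius manifold. The first comes
from relations among tautological classes on $\Mbar_{g,n}$. The second consists
of the Virasoro constraints, a general proof of which has recently been
announced by Liu and Wang \cite{LW}. On a semisimple Frobenius manifold, these
equations have exactly one solution. Uniqueness is due to Dubrovin and Zhang
\cite{DZ}, with a simpler proof by Getzler \cite{G}. Existence, the question on
which \cite{G} ends, follows from the work of Givental \cite{Gi1} and of Faber,
Shadrin and Zvonkine \cite{FSZ}. Teleman \cite{T} showed that homogeneity may
replace the Virasoro constraints.

In this paper, we prove a reconstruction theorem for Frobenius manifolds which
are nowhere semisimple. Let $X$ be a smooth projective curve of genus $h\ge2$.
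Its genus $0$ theory consists of the cup product alone. Its higher-genus theory,
computed by Okounkov and Pandharipande \cite{OP1,OP2}, contains all Hurwitz
numbers of $X$, and the Virasoro constraints leave these undetermined. We show
that they are nevertheless forced by the axioms.

Let $H=H^*(X,\C)$, let $\om\in H^2$ be the class of a point, and let
$\chi=2-2h$. For $\ga\in H^i$, put $p(\ga)=i/2$. Denote the Gromov-Witten
classes of $X$ in degree $d$ by $\Om^X_{g,n,d}$. A cohomological field theory
$\Om$ on $H$ is \textbf{homogeneous} for the Euler vector field of $X$ if
\begin{equation} \label{hom}
\chi\,\pi_*\Om_{g,n+1}(\ga_1,\dots,\ga_n,\om)
= \Bigl( g-1+\sum_ip(\ga_i)-\deg \Bigr)\Om_{g,n}(\ga_1,\dots,\ga_n) ,
\end{equation}
where $\pi$ forgets the last point and $\deg$ is half the cohomological degree.

\begin{theorem} \label{main}
Let $\Om$ be a homogeneous cohomological field theory with unit on $H$ such that
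$$
\Om_{0,n}(\ga_1,\dots,\ga_n)=\int_X\ga_1\dots\ga_n
\qquad\text{and}\qquad \int_{\Mbar_{1,1}}\Om_{1,1}(\om)=-\frac1{24} .
$$
Put $q=\int_{\Mbar_h}\Om_{h,0}$. Then for all $g$ and $n$, and every
tautological class $\xi$,
$$
\int_{\Mbar_{g,n}}\xi\cdot\Om_{g,n}(\ga_1,\dots,\ga_n)
= \sum_{d=0}^\infty q^d\int_{\Mbar_{g,n}}\xi\cdot\Om^X_{g,n,d}(\ga_1,\dots,\ga_n).
$$
In particular, the potential of $\Om$ is the descendant potential of $X$, with
Novikov variable $q$.
\end{theorem}

We assume neither the Virasoro constraints $L_k$, $k\ge1$, nor a degeneration
formula, monodromy invariance, or integrality of degrees. The condition in
genus $1$ is the constant term of the constraint $L_0$. It cannot be omitted,
since $s^{g-1+\sum p(\ga_i)}\Om^X_{g,n,0}$ satisfies the other hypotheses for
every $s\ne0$.

The theorem extends to Frobenius manifolds built from points and curves, in the
sense of Definition \ref{decompose}. This class contains the semisimple
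Frobenius manifolds, and also those of manifolds such as $X\times\mathbb{CP}^n$.

\begin{theorem} \label{general}
Let $\Om$ be a homogeneous cohomological field theory with unit whose Frobenius
manifold decomposes into points and curves of genus at least $2$. Suppose that
the numbers $\int\Om_{1,1}(\ga)$ are those predicted by the decomposition. Then
the potential of $\Om$ is given by Givental's formula, with a Witten-Kontsevich
factor for each point and an Okounkov-Pandharipande factor for each curve. The
only free parameters are the Novikov variables of the curves.
\end{theorem}

The closest earlier result is that of Li, Shen and Zhou \cite{LSZ} for the
elliptic curve and the Fermat cubic. There, a dimension count shows that
topological recursion relations reduce every invariant to genus $1$. For
$h\ge2$, this method fails: the number of unramified covers of degree $d$ is an
invariant of genus $d(h-1)+1$ with no insertions at all. We reach such
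invariants through relations in arbitrarily large genus. If two theories first
differ in degree $d$, we tensor their difference with Witten's $3$-spin class,
and exhibit correlators with poles of unbounded order along the discriminant
unless $d(d-1)=0$ (Section~\ref{higher}). The case $d=1$ is settled by a
stationary phase calculation on the jet-space (Section~\ref{one}).

Our results concern intersection numbers, and we make no claim about the
classes themselves; Pandharipande and Zvonkine \cite{PZ} have constructed
theories on $H$ with non-tautological values. Some restriction on the Frobenius
manifold is also necessary. For an abelian threefold, their method allows one
to add any multiple of the point class to each $\Om_{g,0}$, $g\ge2$.

\section{Field theories on the cohomology of a curve}

\subsection{Numerical theories}
Let $R^*(\Mbar_{g,n})\subset H^*(\Mbar_{g,n},\C)$ be the tautological ring,
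graded by complex degree. It is spanned by monomials in the classes $\psi$ and
$\kappa$, together with pushforwards of tautological classes from boundary
divisors.

\begin{definition}
A \textbf{theory} on a superspace with metric $\eta$ and unit $1$ is a
collection of even multilinear forms
$$
\<\ga_1,\dots,\ga_n\,|\,\xi\>_g , \qquad \xi\in R^*(\Mbar_{g,n}) , \quad
2g-2+n>0 ,
$$
with the following properties:
\begin{enumerate}
\item the forms are invariant under permutations of the marked points;
\item the value on a pushforward along a gluing map is obtained by inserting
$\eta^{-1}$ at the two branches of the node;
\item $\<\ga_1,\dots,\ga_n,1\,|\,\xi\>_g=\<\ga_1,\dots,\ga_n\,|\,\pi_*\xi\>_g$
and $\<\ga_1,\ga_2,1\,|\,1\>_0=\eta(\ga_1,\ga_2)$.
\end{enumerate}
\end{definition}

A cohomological field theory with unit defines a theory by integration. A
theory is determined by its \textbf{correlators}
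$$
\<\tau_{k_1}(\ga_1)\dots\tau_{k_n}(\ga_n)\>_g
= \<\ga_1,\dots,\ga_n\,|\,\psi_1^{k_1}\dots\psi_n^{k_n}\>_g ,
$$
which satisfy the string and dilaton equations. We regard the correlators of
genus $g$ as a linear form, zero in the unstable range, on the free
supercommutative algebra $S$ generated by the symbols $\tau_k(\ga)$.

\subsection{Admissible theories}
From now until Section~\ref{sums}, the superspace is $H=H^*(X,\C)$. Define the
\textbf{degree} $d\in\chi^{-1}\Z$ of $\<\ga_1,\dots,\ga_n\,|\,\xi\>_g$ by
\begin{equation} \label{dim}
\deg\xi = 2g-2+\chi d+\sum_i\bigl(1-p(\ga_i)\bigr) .
\end{equation}
The degree is additive under gluing. We write $\<\dots\>_{g,d}$ for the part of
the theory of degree $d$. Let $N$ be the derivation of $S$ which sends
$\tau_{k+1}(1)$ to $\tau_k(\om)$ and kills the other generators.

\begin{definition}
A theory on $H$ is \textbf{admissible} if it agrees with the Gromov-Witten
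theory of $X$ in genus $0$, if $\<\tau_0(\om)\>_1=-\frac1{24}$, and if
\begin{equation} \label{div}
\<\tau_0(\om)\Gamma\>_{g,d}=\<(d+N)\Gamma\>_{g,d}
\end{equation}
for every monomial $\Gamma\in S$ with $n$ factors, $2g-2+n>0$.
\end{definition}

Equation \eqref{div} is the integral of \eqref{hom} against a monomial in the
classes $\psi_i$. Thus the theory in Theorem~\ref{main} is admissible. So is
the Gromov-Witten theory of $X$, for any value of the Novikov variable.

\begin{proposition} \label{zero}
An admissible theory vanishes in negative degree, and
\begin{equation} \label{const}
\<\ga_1,\dots,\ga_n\,|\,\xi\>_{g,0} = \int_{\Mbar_{g,n}\times X}
\xi\cdot\ga_1\dots\ga_n\cdot c_g(\mathbb{E}^\vee\boxtimes TX) ,
\end{equation}
where $\mathbb{E}$ is the Hodge bundle.
\end{proposition}
\begin{proof}
Both statements hold for the Gromov-Witten theory of $X$. It suffices to show,
by induction on $g$ and then $n$, that any two admissible theories agree in
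degrees $d\le0$. This is given for $g=0$, and follows from the induction
hypothesis if $\xi$ is pushed forward from the boundary.

By Faber and Pandharipande (\cite{FP}, Proposition 2), if $g\ge1$, a monomial
of degree at least $g$ in the classes $\psi$ and $\kappa$ is a sum of
pushforwards of tautological classes from the boundary. Since $\chi d\ge0$,
equation \eqref{dim} gives $\deg\xi\ge g$ unless $g=1$, $d=0$ and every $\ga_i$
lies in $H^2$. The remaining numbers are $\<\tau_0(\om)^n\>_1$. This equals
$-\frac1{24}$ for $n=1$, and vanishes for $n>1$ by \eqref{div}.
\end{proof}

\subsection*{Relationship to prior results}
The vanishing theorem used here was conjectured by Getzler and proved by Ionel
\cite{I}; that the boundary terms are tautological is shown in \cite{FP}. Its
combination with a dimension count is the method of \cite{FSZ} and \cite{LSZ}.

\section{The $3$-spin relations}

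\subsection{Airy integrals}
Let $\phi$ be a variable. We call its two square roots \textbf{colours}, and
denote them by letters $\la$, $\mu$, $\nu$. For a polynomial $f(x)$, let
\begin{equation} \label{Airy}
\I_\la f(z) = \frac{\int f(\la+s)\,e^{-(\la s^2+s^3/3)/z}\,ds}
{\int e^{-\la s^2/z}\,ds} \in \C[\la^{\pm1}][\![z]\!] ,
\end{equation}
where $e^{-s^3/3z}$ is expanded and integrated term by term. This is the
stationary phase expansion at the critical point $\la$ of $x^3/3-\phi x$. We
have
$$
\I_\la1 = 1+\frac{5z}{48\la^3}+\frac{385z^2}{4608\la^6}+\dotsb , \qquad
\I_\la x = \la\Bigl(1-\frac{7z}{48\la^3}-\frac{455z^2}{4608\la^6}+\dotsb\Bigr).
$$
Integration by parts gives
\begin{equation} \label{parts}
\I_\la\bigl((x^2-\phi)f\bigr)=z\,\I_\la(f') .
\end{equation}
For $i,j\in\{0,1\}$, the Wronskian identity for Airy functions reads
\begin{equation} \label{symp}
\sum_\mu\frac1{2\mu}\,\I_\mu x^i(w)\,\I_\mu x^j(-w)=\delta_{i+j,1} .
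\end{equation}
Introduce the power series $T_\la(z)=z\bigl(1-\I_\la1(z)\bigr)=O(z^2)$ and
$$
E_{\la\mu}(z,w) = \frac{2\la\,\delta_{\la\mu}-\I_\la1(z)\,\I_\mu x(w)
-\I_\la x(z)\,\I_\mu1(w)}{z+w} .
$$
We will need the expansions
\begin{equation} \label{E}
E_{\la\la}(0,w)=\frac1{24\la^2}+\frac{35w}{2304\la^5}+\dotsb , \qquad
E_{\la,-\la}(0,w)=\frac1{4\la^2}-\frac{35w}{192\la^5}+\dotsb .
\end{equation}

\subsection{The shifted Witten class}
Let $f_1,\dots,f_n\in\{1,x\}$. Consider stable graphs of genus $g$ with $n$
legs, with a colour at each vertex, and with any number of additional
unlabelled legs, called \textbf{leaves}. Attach to such a graph the product of
the following factors:
\begin{enumerate}
\item $(2\la)^{g(v)-1}$ for a vertex $v$ of colour $\la$;
\item $\I_\la f_i(\psi)$ for the $i$th leg, and $T_\la(\psi)$ for a leaf, at a
vertex of colour $\la$;
\item $E_{\la\mu}(\psi',\psi'')$ for an edge whose ends have colours $\la$ and
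$\mu$.
\end{enumerate}
Let $W_{g,n}(f_1,\dots,f_n)$ be the sum of the pushforwards of these classes to
$\Mbar_{g,n}$, each divided by the number of automorphisms of its graph. Since
$T_\la=O(z^2)$, a vertex of genus $0$ contributes only if it has at least three
flags other than leaves.

\begin{theorem}[Pandharipande, Pixton and Zvonkine \cite{PPZ}] \label{PPZ}
The tautological class $W_{g,n}(f_1,\dots,f_n)$ is a polynomial in $\phi$.
\end{theorem}

Indeed, it is shown in \cite{PPZ} that this graph sum is the shifted $3$-spin
class, which is polynomial in the shift. Our normalization differs from theirs
by a rescaling of $z$.

\subsection{The difference of two theories} \label{difference}
Fix two admissible theories which agree in all degrees less than some $d>0$,
and let $\delta_g$ be the difference of their parts of genus $g$ and degree
$d$. Then $\delta_0=0$, and $\delta_g$ satisfies \eqref{div} for every
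$\Gamma\in S$. Define
$$
\delta^W_g\Bigl(\prod_i\tau_{k_i}(\ga_i\otimes f_i)\Bigr) =
\delta_g\bigl(\ga_1,\dots,\ga_n\,\big|\,
\psi_1^{k_1}\dots\psi_n^{k_n}\,W_{g,n}(f_1,\dots,f_n)\bigr) .
$$

\begin{proposition} \label{root}
The correlators $\delta^W_g$ are polynomials in $\phi$. They are sums over the
above graphs with one distinguished vertex, the \textbf{root}. Each edge
carries the diagonal class of $X$, and each leaf the class $1$. The root is
evaluated by $\delta$, and all other vertices by \eqref{const}.
\end{proposition}
\begin{proof}
The first statement is Theorem~\ref{PPZ}. For the second, apply the gluing axiom
in both theories. By Proposition~\ref{zero}, the vertices have non-negative
degrees, with sum $d$. The terms in which all these degrees are less than $d$
cancel.
\end{proof}

\subsection*{Relationship to prior results}
The proof of Theorem~\ref{PPZ} uses Teleman's classification. The
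interpretation of tautological relations as cancellation of poles along the
discriminant is developed by Janda \cite{J}.

\section{Rigidity in degrees other than one} \label{higher}

\subsection{Branches}
We keep the notation of Section~\ref{difference}. Deleting the root breaks a
graph into \textbf{branches}. A branch is a leg, a leaf or a loop at the root,
or a connected graph joined to the root by one or more edges. If the root has
colour $\la$, the factors of a branch contract to an element of
$S[\la^{\pm1}]$, which is to be inserted at the root.

Expand all factors into monomials in the classes $\psi$. The \textbf{order} of
a term is its number of edges, plus its total degree in the classes $\psi$,
minus its number of leaves. The order of a whole graph is the degree of the
corresponding class on $\Mbar_{g,n}$. By \eqref{dim} at each vertex, only
finitely many branches of given order, with given legs, contribute.

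For a set $B$ of legs, let $Z_B\in S[\la^{\pm1}][\![\eps]\!]$ be the sum of all
branches whose set of legs is $B$, weighted by $\eps^{\text{order}}$ and by
automorphisms. Note that $Z_\emptyset=O(\eps)$. Put
$\delta_\la=\sum_g(2\la)^{g-1}\delta_g$. For $n\ge1$, Proposition~\ref{root}
says that $\delta^W_g\bigl(\prod_i\tau_{k_i}(\ga_i\otimes f_i)\bigr)$ is the
coefficient, in
\begin{equation} \label{branches}
\sum_\la\delta_\la\Bigl(e^{Z_\emptyset}\sum_{\mathcal{P}}
\prod_{B\in\mathcal{P}}Z_B\Bigr) ,
\end{equation}
of the power of $\eps$ given by the right-hand side of \eqref{dim}. Here
$\mathcal{P}$ runs over the partitions of the set of legs.

We use four insertions of the point class:
$$
\zeta_1=\tau_0(\om\otimes1) , \quad \zeta_2=\tau_0(\om\otimes x) , \quad
\zeta_3=\tau_1(\om\otimes1) , \quad \zeta_4=\tau_1(\om\otimes x) .
$$
Write $Z_i$ for $Z_{\{\zeta_i\}}$, and abbreviate
$a_k=(\eps/\la^3)^k\tau_k(\om)$ and $\sigma=\eps^2/\la^5$.

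\begin{lemma} \label{Z}
If two legs in $B$ carry the class $\om$, then $Z_B=0$. Modulo $\eps^3$,
\begin{align*}
Z_1 &= a_0+\tfrac5{48}a_1+\tfrac{385}{4608}a_2
+\sigma\bigl(-\tfrac{35}{2304}a_0^2+\tfrac{455}{55296}a_0\bigr) , \\
\la^{-1}Z_2 &= a_0-\tfrac7{48}a_1-\tfrac{455}{4608}a_2
+\sigma\bigl(\tfrac{37}{2304}a_0^2-\tfrac{385}{55296}a_0\bigr) , \\
\la^{-3}Z_3 &= a_1+\tfrac5{48}a_2-\tfrac7{576}\sigma a_0 , \\
\la^{-4}Z_4 &= a_1-\tfrac7{48}a_2+\tfrac5{576}\sigma a_0 .
\end{align*}
\end{lemma}
\begin{proof}
By \eqref{const}, a branch depends on the classes at its legs only through
their product, and each cycle in it not passing through the root contributes a
factor $\chi\om$. Since $\om^2=0$, the first statement follows. We also see that
a branch with a leg $\tau_k(\om\otimes f)$ is a tree, all of whose insertions
at the root are of the form $\tau_\ell(\om)$.

The branch consisting of the leg alone gives the terms without $\sigma$. For
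any other branch, let $j$ be the amount by which it raises the genus of the
graph. Summing \eqref{dim} over its vertices, we find that its order is
$2j+\sum\ell$. We have $j\ge1$, since a vertex of genus $0$ needs three flags
other than leaves. Thus, modulo $\eps^3$, there are just three further
branches. In listing them, we omit the factor $\eps^2$ and write $E_{\la\mu}$
for $E_{\la\mu}(0,0)$.
\begin{enumerate}
\item A vertex of genus $0$ carries the leg and two edges to the root. This
requires $k=0$, and contributes
$$
\frac12\sum_\mu\frac{f(\mu)}{2\mu}E_{\la\mu}^2\,a_0^2 .
$$
\item A vertex of genus $0$ carries the leg, an edge to the root, and an edge
to a vertex of genus $1$. This requires $k=0$, and contributes
$$
-\frac1{24}\sum_{\mu,\nu}\frac{f(\mu)}{2\mu}E_{\la\mu}E_{\mu\nu}\,a_0 .
$$
\item A vertex of genus $1$ carries the leg and an edge to the root. The
correlators $\<\tau_1(\om)\tau_0(1)\>_1$, $\<\tau_0(\om)\tau_1(1)\>_1$ and
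$\<\tau_0(\om)\tau_0(1)\tau_2(1)\>_1$ all equal $-\frac1{24}$, so the
contribution is the coefficient of $w$ in
$$
-\frac1{24}\sum_\mu\frac{w^k\,\I_\mu f(w)\,E_{\la\mu}(0,w)}{\I_\mu1(w)}\,a_0 .
$$
\end{enumerate}
Now substitute \eqref{E}. After removal of the powers of $\la$ and $a_0$, the
three contributions are as follows:
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
 & \zeta_1 & \zeta_2 & \zeta_3 & \zeta_4 \\ \hline
(1) & -\frac{35}{2304} & \frac{37}{2304} & 0 & 0 \\
(2) & \frac{70}{55296} & -\frac{98}{55296} & 0 & 0 \\
(3) & \frac{385}{55296} & -\frac{287}{55296} & -\frac7{576} & \frac5{576}
\end{array}
$$
The lemma follows.
\end{proof}

\subsection{An insertion with a pole}
We now eliminate $a_1$ and $a_2$ from these four series. Let
$Q=\zeta_2^2-\phi\,\zeta_1^2$, and
$$
G=\zeta_1^2\bigl(4\phi\,Q+7\zeta_2\zeta_3-5\zeta_1\zeta_4\bigr)+6Q^2 .
$$
The coefficients of $G$ are polynomials in $\phi$, but its leading term is
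singular at $\phi=0$.

\begin{corollary} \label{G}
$G(Z_1,\dots,Z_4)=\dfrac{\eps^2}{4\la}\,\tau_0(\om)^4\bigl(\tau_0(\om)-1\bigr)
+O(\eps^3)$.
\end{corollary}
\begin{proof}
Modulo $\eps^3$, we have
\begin{align*}
\la^{-2}Q(Z) &= -\tfrac12a_0a_1+\tfrac1{96}a_1^2-\tfrac{35}{96}a_0a_2
+\sigma a_0^2\bigl(\tfrac1{16}a_0-\tfrac{35}{1152}\bigr) , \\
\la^{-4}(7Z_2Z_3-5Z_1Z_4) &= 2a_0a_1-\tfrac{37}{24}a_1^2+\tfrac{35}{24}a_0a_2
-\tfrac{37}{288}\sigma a_0^2 .
\end{align*}
Four times the first line plus the second is
$-\frac32a_1^2+\frac14\sigma a_0^2(a_0-1)$. After multiplication by $Z_1^2$, the
term in $a_1^2$ is cancelled by $6\la^{-4}Q(Z)^2=\frac32a_0^2a_1^2$.
\end{proof}

\begin{proposition} \label{notone}
If $d\ne1$, then $\delta=0$.
\end{proposition}
\begin{proof}
Suppose that $\delta_g(\Gamma)\ne0$, where
$\Gamma=\prod_{i=1}^n\tau_{k_i}(\ga_i)$. By \eqref{div}, we may assume that
$n\ge1$. Choose $f_1\in\{1,x\}$ so that $\la^{g-1}f_1(\la)$ is even in $\la$,
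let $f_i=1$ for $i>1$, and put
$\tilde\Gamma=\prod_i\tau_{k_i}(\ga_i\otimes f_i)$. By \eqref{dim}, only the
component of $W_{g,n}$ of degree $0$ contributes to $\delta_g^W(\tilde\Gamma)$.
Hence
\begin{equation} \label{nonzero}
\delta^W_g(\tilde\Gamma)=2(2\la)^{g-1}f_1(\la)\,\delta_g(\Gamma)\ne0 .
\end{equation}

Let $K=\sum_ik_i$ and $m\ge0$. A branch contains at most one of the legs
$\zeta_i$. Therefore, by \eqref{branches}, $\delta^W_{g+m}(\tilde\Gamma\,G^m)$
is the coefficient of $\eps^{K+2m}$ in
$\sum_\la\delta_\la\bigl((\mathcal{D}G^m)(Z)\bigr)$, where
$$
\mathcal{D}=e^{Z_\emptyset}\sum_{\mathcal{P}}\prod_{B\in\mathcal{P}}
\Bigl(Z_B+\sum_{i=1}^4Z_{B\cup\{\zeta_i\}}\frac{\p}{\p\zeta_i}\Bigr) ,
$$
and $\mathcal{P}$ runs over the partitions of the $n$ legs of $\tilde\Gamma$.
This operator has order at most $n$, so that
$$
(\mathcal{D}G^m)(Z)=\sum_{j=0}^n\binom mjC_j\,G(Z)^{m-j} ,
$$
with $C_j\in S[\la^{\pm1}][\![\eps]\!]$ independent of $m$.

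Let $b$ be the coefficient of $\eps^2$ in Corollary~\ref{G}. Expanding
$G(Z)^{m-j}$ by the binomial theorem, we see that the coefficient of
$\eps^{K+2m}$ has the form
$$
\sum_{\ell=0}^{K+3n}\binom m\ell\,b^{m-\ell}\,Y_\ell ,
$$
with $Y_\ell\in S[\la^{\pm1}]$ independent of $m$. By \eqref{div},
$$
\delta_\la\bigl((\tau_0(\om)-d)^rY_\ell\bigr)=\delta_\la(N^rY_\ell)=0
$$
for large $r$. Since $d^4(d-1)\ne0$, it follows that there are polynomials
$\Pi_\la\in\C[\la^{\pm1}][m]$ such that, for every $m\ge0$,
$$
\delta^W_{g+m}(\tilde\Gamma\,G^m)
=\sum_\la\Bigl(\frac{d^4(d-1)}{4\la}\Bigr)^m\Pi_\la(m) .
$$

Put $\Pi=\sum_\la\Pi_\la$. For even $m$, the right-hand side is a non-zero
constant times $\phi^{-m/2}\Pi(m)$, while the left-hand side is a polynomial in
$\phi$. The powers of $\phi$ occurring in $\Pi(m)$ are bounded independently of
$m$, so $\Pi(m)=0$ for all large even $m$. Thus $\Pi=0$, and the case $m=0$
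contradicts \eqref{nonzero}.
\end{proof}

\subsection*{Relationship to prior results}
For $h=1$, the Belorousski-Pandharipande relation yields the Chazy equation
\cite{LSZ}, whose linearization at the solution of degree $0$ has symbol
$d^2(d-1)$. Corollary~\ref{G} plays the role of this symbol for a deformation
which begins in an arbitrary genus.

\section{Degree one and the jet-space} \label{one}

In this section, $d=1$ and $\delta\ne0$. Let $g\ge1$ be the least genus for
which $\delta_g\ne0$, and let
$$
F(t)=\sum_n\frac1{n!}\,\delta_g\bigl(t(\psi_1),\dots,t(\psi_n)\bigr) , \qquad
t(z)=\sum_kt_kz^k\in H[\![z]\!] .
$$
Coefficients of odd classes are always taken to be odd variables.

\subsection{Coordinates on the jet-space}
Let $\F_0$ be the genus $0$ potential of $X$, and let $\nabla_k\F_0\in H$ be its
gradient with respect to $t_k$. The series
$$
J(t)=-z+t(z)+\sum_{k\ge0}(-z)^{-k-1}\nabla_k\F_0(t)
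$$
form Givental's Lagrangian cone \cite{Gi2}. Since the quantum product is the cup
product, the cone is ruled by the spaces $ze^{-u/z}H[\![z]\!]$. Its points are
therefore exactly the series
\begin{equation} \label{cone}
-z\exp c(z) , \qquad c(z)=\sum_{k\ge-1}c_kz^k , \quad c_k\in H ,
\end{equation}
where $c_{-1}$ and $c_0$ are formal. We use the components $c_k^\ga$, in a
homogeneous basis of $H$ containing $1$ and $\om$, as coordinates in place of
$t$. Give $c_k^\ga$ the \textbf{weight} $k+p(\ga)$.

\begin{lemma} \label{P}
We have $F=\exp\bigl(-c_{-1}^\om+(2-2g)c_0^1\bigr)P(c)$, where $P$ is a non-zero
polynomial, homogeneous of weight $2(g-h)$, which does not involve $c_{-1}^1$,
$c_{-1}^\om$ or $c_0^1$.
\end{lemma}
\begin{proof}
The derivatives with respect to these three coordinates multiply \eqref{cone}
by $1/z$, $\om/z$ and $1$. By the string equation, \eqref{div} and the dilaton
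equation, they act on $F$ by $0$, $-1$ and $2-2g$. By \eqref{dim}, $F$ has
weight $2g-2+\chi$. The remaining coordinates have positive weight, apart from
the finitely many odd components of $c_{-1}$, so $P$ is a polynomial.
\end{proof}

\subsection{Stationary phase}
Let $V(x)$ be a polynomial with values in $H$, whose coefficients are formal
parameters, and put
$$
c_\la(V)=\log\I_\la\bigl(e^{-V/z}\bigr) .
$$
This is a sum over connected Feynman diagrams with propagator $z/2\la$. The
vertices come from the Taylor coefficients of $-V(\la+s)/z$ and from the term
$-s^3/3z$ in \eqref{Airy}; we call vertices of the latter kind \textbf{cubic}.
A diagram with $k+1$ loops contributes to the coefficient of $z^k$, so that
$c_\la(V)$ defines a point \eqref{cone} of the cone.

\begin{lemma} \label{regular}
The Taylor coefficients in $V$ of
$\sum_\la(2\la)^{g-1}F\bigl(c_\la(V)\bigr)$ are polynomials in $\phi$.
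\end{lemma}
\begin{proof}
By the minimality of $g$, the graphs contributing to $\delta^W_g$ are trees in
which every vertex other than the root has genus $0$. Hence the generating
function of the correlators $\delta_g^W$, at a point
$\mathbf{t}\in(H\oplus Hx)[z]$, equals $\sum_\la(2\la)^{g-1}F(t_\la)$, where the
sums over rooted trees $t_\la$ form the unique formal solution of
\begin{equation} \label{tree}
t_\la(z)=T_\la(z)+\I_\la\mathbf{t}(z)+\sum_\mu\frac1{2\mu}
\operatorname*{Res}_{w=0}E_{\la\mu}(z,w)\,J(t_\mu)(-w)
\end{equation}
which equals $T_\la$ at $\mathbf{t}=0$.

Using \eqref{parts}, reduce $-ze^{-V/z}$ to an expression $\ff$ of degree at
most $1$ in $x$. Its Taylor coefficients in $V$ are polynomials in $\phi$, $z$
and $z^{-1}$, and $\I_\la\ff=-z\exp c_\la(V)$. Denote by $[\,\cdot\,]_+$ the
part of a series with non-negative powers of $z$, and take
$\mathbf{t}=z+[\ff]_+$. We claim that $t_\la=z+[\I_\la\ff]_+$ solves
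\eqref{tree}.

Indeed, $\I_\mu\ff$ lies on the cone, so that $J(t_\mu)=\I_\mu\ff$. Expand the
denominator of $E_{\la\mu}$ in powers of $z/w$. By \eqref{symp}, the sum over
$\mu$ in \eqref{tree} equals $[\I_\la\ff]_+-\I_\la[\ff]_+$. The first two terms
add up to $z+\I_\la[\ff]_+$. This proves the claim, and the lemma follows from
Proposition~\ref{root}.
\end{proof}

Define the \textbf{height} of a monomial $\prod_ic_{k_i}^{\ga_i}$ to be
$\sum_i(k_i+1)$. It is non-negative, and at least as large as the weight.

\begin{lemma} \label{height}
Some monomial of $P$ has height at most $g-h$.
\end{lemma}
\begin{proof}
Among the monomials of $P$ with the fewest factors, choose one,
$\prod_ic_{k_i}^{\ga_i}$, with the fewest factors for which $\ga_i=1$. Let $K$
be its height. We will extract a term proportional to $\la^{g-1-K-h}$ from
Lemma~\ref{regular}.

\emph{Step 1: centring.} Let
$$
U(s)=\theta s+U_{\mathrm{ev}}(s) , \qquad
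U_{\mathrm{ev}}(s)=\sum_{k,\ga}U_k^\ga\,\ga\,s^{2k+2} ,
$$
where $\theta=\sum_{a=1}^{2h}\theta^a\alpha_a$ is a general element of
$H^1(X)$, and there is one parameter $U_k^\ga$ for each variable $c_k^\ga$
occurring in $P$. Take $V=U(x-y)+v\om x$, where $v$ is another formal parameter.
Each Taylor coefficient in $U$ is a polynomial in $y$ of bounded degree. We may
therefore apply the linear form
$$
\Av(y^jv^k)=j!\,\delta_{jk} ,
$$
which replaces $y$ by $\p/\p v$ and then sets $v=0$. It satisfies
$$
\Av\bigl(e^{\la v}\Phi(y-\la,v)\bigr)=\Av\,\Phi(y,v) .
$$
In the coordinate $s=x-\la$, we have $V=U\bigl(s-(y-\la)\bigr)+v\om s+\la v\om$.
By Lemma~\ref{P}, the last term multiplies $F$ by $e^{\la v}$. Let $\Phi_\la$ be
the value of $F$ at $c_\la\bigl(U(s-y)+v\om s\bigr)$. Multiplying the series of
Lemma~\ref{regular} by $y^r$ and applying $\Av$, we find that
\begin{equation} \label{centred}
\sum_\la(2\la)^{g-1}\Av\bigl((\la+y)^r\,\Phi_\la\bigr) , \qquad r=0,1 ,
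\end{equation}
has Taylor coefficients which are polynomials in $\phi$. We calculate the
coefficient of
$$
M=\theta^1\dots\theta^{2h}\prod_iU_{k_i}^{\ga_i} .
$$

\emph{Step 2: removal of the cubic vertices.} Introduce a grading in which the
coefficient of $\ga s^n$ in the potential has degree $n-2+2p(\ga)$. Thus
$U_k^\ga$, $\theta^a$, $v$ and $y$ have degrees $2k+2p(\ga)$, $0$, $1$ and $-1$.
A connected diagram with $m$ cubic vertices contributes to $c_k^\ga$ a term of
degree $2k+2p(\ga)-m$. By Lemma~\ref{P}, the terms of $\Phi_\la$ have degree at
most $4(g-h)$, with equality exactly when no cubic vertex occurs.

The monomial $M$ has degree $4(g-h)$, and $\Av$ preserves degrees. In
calculating the coefficient of $M$, we may therefore replace $\la+y$ by $\la$
in \eqref{centred}, and $\I_\la$ by the Gaussian average $\I^0$ with weight
$e^{-\la s^2/z}$.

\emph{Step 3: the Gaussian integral.} Translating $s$ by $y$, we obtain
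$$
c(z)=-\frac{\la y^2+yv\om}{z}
+\log\I^0\bigl(e^{-(U_{\mathrm{ev}}(s)+bs)/z}\bigr) , \qquad
b=2\la y+\theta+v\om .
$$
The second term is a power series in
$$
b^2=\beta+4\la y(\la y+\theta) , \qquad \beta=\theta^2+4\la yv\om .
$$
Only monomials $y^jv^k$ with $j\ge k$ occur. Those with $j>k$ span an ideal
which is killed by $\Av$, and we work modulo this ideal. Since $\beta$ is a
multiple of $\om$, we have $\beta^2=0$, and
\begin{equation} \label{c}
c(z)=\log\I^0\bigl(e^{-U_{\mathrm{ev}}/z}\bigr)+\frac{\theta^2}{4\la z}
+\frac{\beta}{2z^2}\biggl(\frac{\I^0\bigl(s^2e^{-U_{\mathrm{ev}}/z}\bigr)}
{\I^0\bigl(e^{-U_{\mathrm{ev}}/z}\bigr)}-\frac z{2\la}\biggr) .
\end{equation}
The middle term affects only $c_{-1}^\om$. The last term is a multiple of $\om$,
involves only those $U_k^\ga$ with $\ga=1$, and vanishes when they do. The part
of the first term which is linear in $U_{\mathrm{ev}}$ is
$$
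-\sum_{k,\ga}\frac{(2k+1)!!}{(2\la)^{k+1}}\,U_k^\ga\,\ga\,z^k .
$$

In particular, all variables of $P$ vanish when $U_{\mathrm{ev}}=0$. Since our
monomial has the fewest factors, only the linear parts of these variables
contribute to the coefficient of $M$, and the exponential in Lemma~\ref{P} may
be evaluated at $U_{\mathrm{ev}}=0$. A contribution involving the last term of
\eqref{c} would come from a monomial of $P$ with the same number of factors but
fewer factors $c_k^1$, and there is no such monomial.

Up to a non-zero constant, the coefficient of $M$ in $\Av\,\Phi_\la$ is thus
$\la^{-K}$ times the coefficient of $\theta^1\dots\theta^{2h}$ in
$\exp\bigl(-\frac1{4\la}\int_X\theta^2\bigr)$. The intersection form on
$H^1(X)$ is non-degenerate, so this equals $C\la^{-K-h}$, where $C\ne0$ does
not depend on the colour.

The coefficient of $M$ in \eqref{centred} is
$2^{g-1}C\sum_\la\la^{g-1-K-h+r}$. Choose $r\in\{0,1\}$ so that the exponent is
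even. It must then be non-negative, whence $K\le g-h$.
\end{proof}

\begin{proposition} \label{degreeone}
If $d=1$ and $\delta\ne0$, the two theories have different correlators of genus
$h$ with no insertions.
\end{proposition}
\begin{proof}
The monomial of Lemma~\ref{height} has weight $2(g-h)$, so its height $K$
satisfies $0\le K\le g-h$ and $2(g-h)\le K$. Hence $g=h$, and both the height
and the weight are $0$. The only variables of $P$ of height $0$ have weight
$-\frac12$. Therefore the monomial is constant, and $F(0)\ne0$.
\end{proof}

We can now prove Theorem~\ref{main}, in a slightly stronger form.

\begin{theorem} \label{admissible}
Every admissible theory is the Gromov-Witten theory of $X$, for a unique value
$q\in\C$ of the Novikov variable.
\end{theorem}
\begin{proof}
Let $q$ be the correlator of genus $h$ with no insertions. The corresponding
Gromov-Witten invariant has degree $1$ and counts the identity map of $X$, so
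this is the only possible value. Suppose that the two theories differ. By
Proposition~\ref{zero}, there is a least degree $d$ in which they do, and $d>0$.
Proposition~\ref{notone} gives $d=1$. Proposition~\ref{degreeone} now
contradicts the choice of $q$.
\end{proof}

\subsection*{Relationship to prior results}
The description of tree sums by the Lagrangian cone is due to Givental
\cite{Gi2}. Our coordinates are a form of the jet coordinates of \cite{G}:
$-c_{-1}$ is the point $u$ of the Frobenius manifold, and the other $c_k$ encode
the intrinsic series $\mathbf{s}(z)$ of Section 2.6 of that paper.
Lemma~\ref{height} is an analogue of Ionel's vanishing theorem, in which the
odd cohomology of $X$ improves the bound by about $h$.

\section{Frobenius manifolds built from points and curves} \label{sums}

\subsection{Decompositions}
Let $X_1,\dots,X_m$ be points or curves of genus at least $2$, and let
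$\Delta_1,\dots,\Delta_m\in\C^\times$. Give $H_i=H^*(X_i,\C)$ the Poincar\'e
metric divided by $\Delta_i$. Let $\Om^{(q)}$ be the direct sum of the
Gromov-Witten theories of the $X_i$, with Novikov variables $q_i$, multiplied
by $\Delta_i^{g-1}$ in genus $g$.

We recall two facts from \cite{Gi1}; see also \cite{T} and \cite{PPZ}. First,
the potential $\exp\sum_g\hbar^{g-1}\F_g$ of a homogeneous theory is an
eigenvector of the quantization of
$$
\ell=z\p_z+\mu+\tfrac12+z^{-1}\mathcal{U} ,
$$
where $\mu$ now denotes the grading operator, and $\mathcal{U}$ is
multiplication by the Euler vector field. Second, symplectic power series
$R(z)=1+O(z)$ act on cohomological field theories with unit. On potentials, the
action is by the quantization of $R$, which conjugates quantized quadratic
operators as it does their classical counterparts, up to additive constants.

Let $\ell_i$ be the operator $\ell$ for $X_i$, with $\mu=p-\frac12\dim X_i$.

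\begin{definition} \label{decompose}
The Frobenius manifold of a homogeneous theory $\Om$ \textbf{decomposes} into
$X_1,\dots,X_m$ if its Frobenius algebra is identified with $\bigoplus_iH_i$,
and there are a symplectic series $R$ and numbers $u_i$ such that
\begin{enumerate}
\item $\Om$ and $R\cdot\Om^{(q)}$ agree in genus $0$;
\item $R^{-1}\ell R=\bigoplus_i(\ell_i+z^{-1}u_i)$.
\end{enumerate}
The \textbf{predicted} value of $\int\Om_{1,1}(\ga)$ is
$\int(R\cdot\Om^{(q)})_{1,1}(\ga)$.
\end{definition}

None of these conditions depends on $q$. A semisimple Frobenius manifold
decomposes into points \cite{Gi1,T}. Tensoring its series $R$ with the identity
of $H^*(X)$, we see that its tensor product with the Frobenius manifold of $X$
decomposes into copies of $X$.

\subsection{Reconstruction}
\begin{lemma} \label{split}
Consider a theory whose genus $0$ part is
$\eta(1,\ga_1\dots\ga_n)\int\xi$, and let $e$ be an idempotent. If
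$e\ga_1=\ga_1$ and $e\ga_2=0$, then $\<\ga_1,\dots,\ga_n\,|\,\xi\>_g=0$.
\end{lemma}
\begin{proof}
We use induction on $g$, the case $g=0$ being clear. Let $\mathcal{I}$ be the
ideal spanned by pushforwards of tautological classes from strata with no
vertex of genus $g$. Stable graphs are connected, and the summands cut out by
$e$ and $1-e$ are orthogonal. Hence the lemma holds for $\xi\in\mathcal{I}$, by
the induction hypothesis.

For $i\ne j$, let $D_{ij}$ be the sum of the divisors on which the points $i$
and $j$ lie on a rational tail. Let $-D_{ii}$ be the pullback of $\psi$ from
$\Mbar_{g,1}$ by the map retaining the $i$th point. These classes are compatible
with forgetting points. For vectors $a$ and $b$ with sum zero, put
$B(a,b)=\sum a_ib_jD_{ij}$. Pixton's double ramification relation in degree
$g+1$, proved by Clader and Janda \cite{CJ}, gives
$B(a,a)^{g+1}\in\mathcal{I}$. Hence $B(a,b)^{3g+1}\in\mathcal{I}$.

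Polarizing in $b$, we see that any product of $3g+1$ of the classes
$D_{1j}-D_{2j}-(D_{12}-D_{22})$ lies in $\mathcal{I}$. The class
$D_{12}-D_{22}$ is pulled back from $\Mbar_{g,2}$, so its $3g$th power is zero.
Therefore
$$
\Xi=\prod_{j=n+1}^{n+6g}(D_{1j}-D_{2j})\in\mathcal{I} .
$$
On the other hand,
$$
\<\ga_1,\dots,\ga_n,e\,|\,D_{i,n+1}\,\pi^*\xi\>_g
=\<\ga_1,\dots,e\ga_i,\dots,\ga_n\,|\,\xi\>_g .
$$
Indeed, on a tail carrying further marked points, the integrand is pulled back
by forgetting the point $n+1$, and so has integral zero. Applying this identity
$6g$ times, we obtain
$$
\<\ga_1,\dots,\ga_n\,|\,\xi\>_g
=\<\ga_1,\dots,\ga_n,e,\dots,e\,|\,\Xi\cdot\pi^*\xi\>_g=0 . \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
We must show that $\Om$ has the same correlators as $R\cdot\Om^{(q)}$ for some
$q$. The theory $\Om'=R^{-1}\cdot\Om$ agrees with $\Om^{(q)}$ in genus $0$. It
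also has the same numbers $\int\Om'_{1,1}(\ga)$, since $R$ changes these by
terms which are determined in genus $0$.

By Lemma~\ref{split}, the theory defined by $\Om'$ is a direct sum of theories
on the spaces $H_i$, with units $1_i$. (For $n=0$, the $i$th summand is
$\<1_i\,|\,\psi_1\pi^*\xi\>_g/(2g-2)$.) The potential of $\Om'$ is an
eigenvector of the quantization of $\bigoplus_i(\ell_i+z^{-1}u_i)$. Restrict
this equation to $H_i$. The term in $u_i$ vanishes by the string equation, and
what remains, together with the dilaton equation, is the homogeneity of the
$i$th summand.

Divide this summand by $\Delta_i^{g-1}$ in genus $g$. If $X_i$ is a curve, the
result is admissible, and Theorem~\ref{admissible} applies. If $X_i$ is a point,
only classes $\xi$ of degree $3g-3+n$ contribute. This degree is at least $g$,
and the induction of Proposition~\ref{zero} shows that the result is the theory
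of a point.
\end{proof}

\subsection*{Relationship to prior results}
When every $X_i$ is a point, the hypothesis in genus $1$ is not used, and
Theorem~\ref{general} is the numerical form of Teleman's theorem \cite{T}. The
expression of the Gromov-Witten theory of a product with a semisimple factor as
a Givental transform is used by Tseng \cite{Ts} to study Virasoro constraints.
Theorem~\ref{general} shows that, when the other factor is a curve of genus at
least $2$, the axioms allow no other potential.

\end{document}
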